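\documentclass[11pt,reqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\title{\bf\Large Blow-up above the parabolic-elliptic damping threshold in a logistic chemotaxis system with fast signal diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the fully parabolic Keller--Segel system with logistic source $\alpha u-\mu u^2$ and signal relaxation time $\eps$ in dimension $N\ge3$. For $\eps=0$, all solutions are known to be global and bounded if $\mu>(N-2)/N$. We prove that this criterion fails for arbitrarily fast signals. There is an interval of values of $\mu$ around $(N-2)/N$, independent of $\eps$, for which finite-time blow-up occurs in every smooth bounded domain and for every sufficiently small $\eps>0$. The critical damping is therefore discontinuous in the fast signal diffusion limit, already in three dimensions. The blow-up is asymptotically self-similar. Its profile has a dense core, a plateau and a front, and is constructed by shooting through a resonant stagnation point, which we analyse in complex time.
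\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Chemotaxis model with intra-specific competition}

Let $\Omega\subset\R^N$ be a bounded domain with smooth boundary $\Gamma$ and outer normal $\nu$. The basic model for a population that is attracted by its own signal and limited by competition is
\begin{equation}\label{KS}
\left\{\begin{aligned}
&\partial_tu-\Delta u+\nabla\cdot(u\nabla v)=\alpha u-\mu u^2&&\text{in }\Omega\times(0,T),\\
&\eps\partial_tv-\Delta v+v=u&&\text{in }\Omega\times(0,T),\\
&\nabla u\cdot\nu=\nabla v\cdot\nu=0&&\text{on }\Gamma\times(0,T),\\
&(u,v)|_{t=0}=(u_0,v_0)&&\text{in }\Omega .
\end{aligned}\right.
\end{equation}
Here $u$ is the population density, $v$ is the signal concentration, $\alpha\in\R$ is the growth rate, and $\mu>0$ measures competition. The relaxation time $\eps>0$ is the ratio of the diffusivity of the population to that of the signal. A chemotactic coefficient $\chi>0$ can be restored by replacing $\mu$ with $\mu/\chi$. Non-negative data in $C(\overline\Omega)\times W^{1,\infty}(\Omega)$ generate a unique classical solution on a maximal interval $[0,T_{\max})$, see \cite{Win}.

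In two dimensions, every $\mu>0$ prevents blow-up \cite{OTYM}. In higher dimensions, Winkler \cite{Win} proved boundedness in convex domains for large $\mu$, and Jiang \cite{Jia} showed that $\mu>N/4$ suffices there for every $\eps>0$. Fuest, Lankeit and Mizukami \cite{FLM} obtained blow-up for $\eps=1$ when $\mu u^2$ is weakened to $\mu u^s$ with $1\le s<N/(N-1)$. Their result does not reach quadratic damping; see also the discussion in \cite{Fue2}.

\subsection{Fast signal diffusion limit}

Signals usually diffuse much faster than individuals, and \eqref{KS} is often replaced by
\begin{equation}\label{PE}
\partial_tu-\Delta u+\nabla\cdot(u\nabla v)=\alpha u-\mu u^2,\qquad -\Delta v+v=u .
\end{equation}
The limit $\eps\to0$ was justified for the Keller--Segel system with small data by Mizukami \cite{Miz}, and under a priori bounds for Keller--Segel(-fluid) systems by Wang, Winkler and Xiang \cite{WWX}. Reisch, Tran and Yang \cite{RTY} treated large data for a planar system with two prey and one predator. They proved global existence for every $\eps$, with convergence rates, and observed that their method extends to general planar systems with competitive or logistic kinetics. System \eqref{KS} is the one-species member of that class.

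For $N\ge3$, the behaviour of \eqref{PE} is governed by the number
\[
\mu_N:=\frac{N-2}{N}.
\]
All solutions are global and bounded if $\mu>\mu_N$, by Tello and Winkler \cite{TW}, and global if $\mu=\mu_N$, by Kang and Stevens \cite{KS}. For variants with simplified elliptic equations, blow-up was found by Fuest \cite{Fue1} when $N\ge5$ and $\mu<(N-4)/N$, and by Liu, Wang and Zhou \cite{LWZ} in $\R^3$ for every $\mu<\mu_3=1/3$.

It is natural to expect that $\mu>\mu_N$ also prevents blow-up in \eqref{KS}, at least for small $\eps$. Maximal regularity gives a condition of this form up to a constant factor \cite{ZL}. Moreover, Fuest \cite{Fue2} recently proved that for $N=3$ and $\eps=1$ even $\mu\ge0.2205$ suffices. At that relaxation time, the parabolic signal equation has a regularising effect.

\subsection{Main goal and organisation}

{\bf Main goal and challenges}: We show that this expectation is false in every dimension $N\ge3$. The singularities cannot be obtained by perturbing blow-up solutions of \eqref{PE} with the same $\mu>\mu_N$, because there are none. They live on the diffusive scale of the signal, $|x|\sim\sqrt{(T-t)/\eps}$. On that scale $\eps\partial_tv$ is of leading order, while the diffusion of the population is a singular perturbation.

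\medskip\noindent
{\bf Organisation}: Section~\ref{sec:main} contains the results. The self-similar profile is constructed in Sections~\ref{sec:core}--\ref{sec:shoot}, and it is transplanted to bounded domains in Section~\ref{sec:domain}. Section~\ref{sec:comments} discusses the scope of the results. The Appendix states the standard tools that we use.

\medskip\noindent
{\bf Notation}: We identify radial functions with functions of $r=|y|$. The letter $C$ denotes positive constants whose dependence is specified in each section. We write $A\asymp B$ if $C^{-1}B\le A\le CB$. Complex powers are principal values.

\section{Main results and key ideas}\label{sec:main}

If the lower-order terms $\alpha u$ and $v$ are dropped from \eqref{KS}, then
\begin{equation}\label{ansatz}
\bar u=\frac{U(y)}{T-t},\qquad \bar v=\frac{V(y)-c\log(T-t)}{\eps},\qquad y=\frac{\sqrt\eps\,x}{\sqrt{T-t}},
\end{equation}
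is a solution on $\R^N$ precisely when
\begin{equation}\label{profile}
U+\tfrac12y\cdot\nabla U=\eps\Delta U-\nabla\cdot(U\nabla V)-\mu U^2,\qquad c+\tfrac12y\cdot\nabla V=\Delta V+U .
\end{equation}
The mechanism behind our solution is the lag of the signal. In most of the aggregate $\partial_t\bar v<0$, and hence $-\Delta\bar v=\bar u-\eps\partial_t\bar v>\bar u$. The attraction there is stronger than an elliptic signal would provide. The construction has four ingredients.

\begin{itemize}
\item \textit{Dense core}: For large $U(0)$, competition consumes mass near the origin and sustains an inflow. The velocity $P=r/2+V'$ in similarity variables is negative there, and $U$ decreases towards a plateau near $1/(1-\mu)$. See Lemma~\ref{lem:core}.
\item \textit{Resonant stagnation point}: On the plateau, the lag makes $P$ vanish at a radius $r_0$. For $\eps=0$, the deviation from the plateau behaves like $(r_0-r)^\gamma$ with a large exponent $\gamma$. Smooth passage forces $\gamma$ to be close to an integer. If that integer is odd, the excess density left by the core returns beyond $r_0$ as a deficit, which grows into a front.
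\item \textit{Continuation in complex time}: Near $r_0$, the deviation is exponentially small in $\gamma$. We bypass this region along a complex path on which the deviation has almost constant modulus. The path returns to the real axis at a finite radius because $\cot\frac{2\pi}{N+2}>0$, that is, because $N\ge3$. See Lemmas~\ref{lem:limit}--\ref{lem:front}.
\item \textit{Shooting}: For small $\eps>0$, a derivative of $\log U$ of order greater than $\gamma$ detects the unstable mode created by diffusion. A topological argument in $(U(0),c)$ removes this mode together with the Gaussian growth of $V'$. See Lemma~\ref{lem:exit}.
\end{itemize}

\begin{theorem}[Self-similar profile]\label{thm:profile}
Let $N\ge3$. There are $\delta_0,\eps_0>0$, depending only on $N$, such that whenever
\begin{equation}\label{range}
|\mu-\mu_N|\le\delta_0,\qquad 0<\eps\le\eps_0,
\end{equation}
system \eqref{profile} has a smooth radial solution on $\R^N$ with $U>0$ and $c\ge0$. As $r\to\infty$, the function $r^2U$ has a finite positive limit, $U'=O(r^{-3})$, and $V'=-2c/r+O(r^{-3})$.
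\end{theorem}

The linearisation at this profile has only finitely many non-decaying modes. By adjusting finitely many parameters in the initial data, we can therefore restore the boundary conditions and the lower-order terms.

\begin{theorem}[Blow-up above the parabolic-elliptic threshold]\label{thm:main}
Let $N\ge3$ and assume \eqref{range}. Let $\Omega\subset\R^N$ be any smooth bounded domain, $x_0\in\Omega$ and $\alpha\in\R$. Let $u_*,v_*\in C^2(\overline\Omega)$ be non-negative with zero normal derivatives, and let $1\le p<N/2$ and $1\le q<N$. For every $\iota>0$ there are $T\in(0,\iota)$ and non-negative data $(u_0,v_0)\in(u_*,v_*)+C_c^\infty(\Omega)^2$ such that
\[
\|u_0-u_*\|_{L^p(\Omega)}+\|v_0-v_*\|_{W^{1,q}(\Omega)}<\iota
\]
and the classical solution of \eqref{KS} has $T_{\max}=T$. Moreover, for some $C,\sigma>0$,
\begin{equation}\label{asymp}
\sup_{x\in\Omega}\left|(T-t)u(x,t)-U\Big(\frac{\sqrt\eps\,(x-x_0)}{\sqrt{T-t}}\Big)\right|\le C(T-t)^\sigma,\qquad 0\le t<T.
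\end{equation}
\end{theorem}

Fix $\Omega$ and $\alpha$. Let $\mu^*(\eps)$ be the infimum of all $m>0$ such that every non-negative classical solution is global whenever $\mu>m$. The value $\eps=0$ refers to \eqref{PE}. Theorem~\ref{thm:main}, applied with $\iota=\eps$, and the result of \cite{TW} give the following.

\begin{corollary}[Discontinuity in the fast signal diffusion limit]\label{cor}
For $N\ge3$,
\[
\mu^*(0)\le\mu_N<\mu_N+\delta_0\le\inf_{0<\eps\le\eps_0}\mu^*(\eps).
\]
If $\mu_N<\mu\le\mu_N+\delta_0$ and $u_*,v_*,p,q$ are as above, then there are data $(u_0^\eps,v_0^\eps)\to(u_*,v_*)$ in $L^p(\Omega)\times W^{1,q}(\Omega)$ whose blow-up times in \eqref{KS} tend to zero as $\eps\to0$. The solution of \eqref{PE} with datum $u_*$ is nevertheless global and bounded.
\end{corollary}

\begin{remark}
For $N=3$, Corollary~\ref{cor} and \cite{Fue2} give $\mu^*(1)\le0.2205<1/3<\mu^*(\eps)$ for small $\eps>0$. Thus, for a fixed $\mu$ slightly above $1/3$, all solutions are bounded at $\eps=0$ and at $\eps=1$, while blow-up occurs for every $\eps\in(0,\eps_0]$.
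\end{remark}

\section{The core of the profile}\label{sec:core}

Let $k$ be a large odd integer, and set
\[
h=\frac1{(N+2)k},\qquad c_*=h^{1+1/N},\qquad \theta=\frac1{1-\mu},\qquad \delta=\theta-\frac N2,\qquad K=4N .
\]
Note that $\delta=0$ corresponds to $\mu=\mu_N$. Throughout the construction we assume
\begin{equation}\label{par}
|\delta|\le c_*,\qquad 0\le c\le c_* .
\end{equation}
In this section and the next, constants depend only on $N$ unless indicated otherwise. Put
\[
P=\frac r2+V',\qquad z=c+\frac{rV'}2=c-\frac{r^2}4+\frac{rP}2 .
\]
For radial functions, \eqref{profile} becomes
\begin{equation}\label{ode}
\eps\Big(U''+\frac{N-1}rU'\Big)=PU'+U\Big(1+z-\frac U\theta\Big),\qquad P'+\frac{N-1}rP=\frac N2+z-U .
\end{equation}
The second equation is equivalent to
\begin{equation}\label{Veq}
\big(r^{N-1}e^{-r^2/4}V'\big)'=r^{N-1}e^{-r^2/4}(c-U).
\end{equation}
For $p\ge1$, the two equations together give
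\begin{equation}\label{Lp}
\frac{\big(r^{N-1}(\eps(U^p)'-PU^p)\big)'}{r^{N-1}}
=\eps p(p-1)U^{p-2}U'^2+\Big(p-\frac N2+(p-1)z\Big)U^p+\Big(1-\frac p\theta\Big)U^{p+1}.
\end{equation}

We solve \eqref{ode} with $U(0)=b>K$ and $U'(0)=P(0)=0$. The usual Volterra formulation gives a unique local solution, which is smooth as a radial function and depends continuously on $(b,c)$. Let $r_1$ be the first radius at which $U=K$, with $r_1=\infty$ if there is none.

\begin{lemma}[Core estimates]\label{lem:core}
There are $r_c\in(0,1]$ and $C_0>1$ such that the following hold for all large $k$ and all $\eps>0$.
\begin{itemize}
\item[a)] The solution exists up to $\min\{r_1,r_c\}$, and for $0<r\le\min\{r_1,r_c\}$,
\[
0<-rU'/U\le C_0,\qquad U/C_0\le-P/r\le C_0U .
\]
\item[b)] For fixed $\eps$, and uniformly in $c$, we have $r_1\to0$ as $b\searrow K$, and $r_1>r_c$ for large $b$.
\end{itemize}
\end{lemma}

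\begin{proof}
We may assume $c\le1$, $\theta\le N$ and $\mu\ge1/4$. Consider $r\le\min\{r_1,1\}$, and let $m=\int_0^rU\rho^{N-1}d\rho\ge4r^N$. By \eqref{Veq},
\[
\tfrac{11}{12}m\le-r^{N-1}V'\le2m,\qquad\text{and so}\qquad \tfrac12m\le-r^{N-1}P\le2m .
\]
In particular $z\le1$ and $1+z-U/\theta<0$. The first equation in \eqref{ode} then gives $U'<0$. Hence $K\le U\le b$, and the solution exists throughout this range.

Taking $p=1$ in \eqref{Lp}, we find
\begin{equation}\label{flux}
r^{N-1}\big(|P|U-\eps|U'|\big)=\int_0^rU\Big(\mu U+1-\frac N2\Big)\rho^{N-1}d\rho\ge\frac18\int_0^rU^2\rho^{N-1}d\rho .
\end{equation}
The left side is at most $2mU$, and the last integral is at least $Nm^2r^{-N}$. Thus $m\le16r^NU/N$. Since also $m\ge r^NU/N$, we obtain $-P/r\asymp U$ and $z\ge-Cr^2U$.

The last integral in \eqref{flux} is also at least $Um$. Therefore $\xi=-U'/U$ satisfies $\eps\xi\le\frac{15}{16}|P|$, and
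\[
\frac\eps r(r\xi)'\le\eps\Big(\xi'+\frac{N-1}r\xi\Big)=\eps\xi^2-|P|\xi+\frac U\theta-1-z\le U\Big(C-\frac{r\xi}C\Big).
\]
As $r\xi$ vanishes at the origin, this proves a).

The first claim in b) follows from $N\eps U''(0)=b(1+c-b/\theta)\le-2b$. For the second, take $p=(N-1)/2$ in \eqref{Lp}. Then $1-p/\theta\to1/N$ as $k\to\infty$. If $r_c$ is small, the right side of \eqref{Lp} is at least $U^{p+1}/(4N)-C$ for $r\le\min\{r_1,r_c\}$. Consequently, $r_1\le r_c$ implies
\[
\int_0^{r_1}U^{p+1}r^{N-1}dr\le C .
\]
On the other hand, $\eps|U'|\le|P|U\le C_0rU^2$. For $b>2K$ we thus have $U\ge b/2$ on $r\le C^{-1}\sqrt{\eps/b}$, and the integral is at least $C^{-1}\eps^{N/2}b^{1/2}$. This is impossible for large $b$.
\end{proof}

\section{The profile without diffusion of the population}\label{sec:reduced}

\subsection{Slow-fast formulation}

Outside the core we first study the \textit{reduced system}
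\begin{equation}\label{red}
PU'=-U\Big(1+z-\frac U\theta\Big),\qquad P'+\frac{N-1}rP=\frac N2+z-U .
\end{equation}
Define a length $\ell\asymp\sqrt h$, new unknowns $Y=(w,X,g)$ and a time $s$ by
\begin{equation}\label{vars}
\ell^2=\frac{4(N+2)h}{\theta-1},\quad w=\frac\theta U,\quad X=\Big(\frac r\ell\Big)^N,\quad g=\frac{r^{N-1}Pw^{-\theta}}{h\ell^N},\quad \frac{dr}{ds}=\frac P{h(1+z)} .
\end{equation}
From \eqref{red} we get $Pw'=(1+z)w-1$ and $Pg'=-g\,(\delta+(\theta-1)z)$. With dots denoting $s$-derivatives, this gives
\begin{equation}\label{sf}
h\dot w=w-\frac1{1+z},\qquad \dot X=\frac{Ngw^\theta}{1+z},\qquad \dot g=\frac g{1+z}\Big((N+2)Z-\frac{\delta+(\theta-1)c}h\Big),
\end{equation}
where
\[
Z=X^{2/N}\Big(1-\frac{2hgw^\theta}X\Big),\qquad z=c-\frac{\ell^2}4Z .
\]
By \eqref{par}, the constant $(\delta+(\theta-1)c)/h$ is $O(h^{1/N})$.

\begin{definition}
A datum $(\delta,c,r_1,P(r_1))$ is \textit{admissible} if \eqref{par} holds and, with $U(r_1)=K$,
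\[
K/C_0\le-P(r_1)/r_1\le C_0K,\qquad a:=-g(r_1)\in[\tfrac12,2].
\]
The solution of \eqref{red} for $r\ge r_1$ with this datum is called a \textit{reduced solution}.
\end{definition}

For fixed $k$, the admissible data form a compact set. They satisfy $X(r_1)\asymp h$, because $P/r=hgw^\theta/X$. While $P<0$, increasing $r$ corresponds to decreasing $s$. In this section, $o(1)$ refers to $k\to\infty$, uniformly over admissible data, unless another limit is specified.

\subsection{Continuation in complex time}

The formal limit of \eqref{sf} is $w=1$ together with
\begin{equation}\label{lim}
\dot X=Ng,\qquad \dot g=(N+2)gX^{2/N},\qquad (X,g)(0)=(0,-a).
\end{equation}
Equivalently, $g=X^{1+2/N}-a$ and $\dot X=N(X^{1+2/N}-a)$, so the solution is unique. Set
\[
\kappa_a=(N+2)a^{2/(N+2)},\qquad H_a=\Big\{s\in\mathbb C:\ \re s\le0,\ |\im s|\le\frac{3\pi}{2\kappa_a}\Big\}.
\]

\begin{lemma}[Limiting flow]\label{lem:limit}
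The solution $(X_a,g_a)$ of \eqref{lim} extends continuously to $H_a$, and holomorphically near $H_a\setminus\{0\}$. On $H_a\setminus\{0\}$ we have $X_a\ne0$ and $|\arg X_a|\le N\pi/(N+2)$. As $\re s\to-\infty$, the solution tends uniformly to $(a^{N/(N+2)},0)$. On the line $\im s=\pi/\kappa_a$, both $X_a$ and $g_a$ are real and positive.
\end{lemma}

\begin{proof}
By scaling, we may assume $a=1$. In terms of $\xi=X^{1+2/N}$,
\[
(N+2)s=-\int_0^\xi t^{-2/(N+2)}(1-t)^{-1}dt .
\]
The right side is a Schwarz--Christoffel map of the upper half-plane onto an unbounded triangle. It maps $(0,1)$ onto the negative real axis and $(1,\infty)$ onto a horizontal half-line at height $-\pi$. It maps $(-\infty,0)$ onto the segment from $0$ in the direction $e^{-2\pi i/(N+2)}$. The image of $\xi=\infty$ is therefore
\[
\pi\cot\frac{2\pi}{N+2}-i\pi .
\]
Since $N\ge3$, this vertex has positive real part. Hence the triangle contains all points with non-positive real part and imaginary part in $(-\pi,0)$. The lemma follows by inverting the map and reflecting across the horizontal sides.
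\end{proof}

\begin{lemma}[Continuation]\label{lem:cont}
Let $k$ be large. As $r$ increases, each reduced solution reaches the value $w=1-\sqrt h$. Choose $s=0$ at the first such point. Then $Y$ extends holomorphically to a neighbourhood of $H_a$, and on $H_a$,
\begin{equation}\label{key}
w(s)=1-\sqrt h\,e^{s/h}+O(h),\qquad (X,g)=(X_a,g_a)+o(1),\qquad z=O(h).
\end{equation}
As $s\to-\infty$, it converges exponentially to an equilibrium $Y_0=(w_0,X_0,0)$, uniformly over admissible data. The linearisation at $Y_0$ has eigenvalues $0$, $\kappa=\kappa_a+o(1)$ and $1/h$. The last one has eigenvector $(1,0,0)$.
\end{lemma}

\begin{proof}
\textit{Step 1.} Let $s_1$ be the time corresponding to $r_1$. Let $s$ decrease from $s_1$ by at most $h\log(1/h)$. As long as $\theta/K\le w\le1$, equations \eqref{sf} give $g=-a+o(1)$, $C^{-1}h\le X\le Ch\log(1/h)$ and $z=O(h)$. Therefore
\[
w=1-(1-\theta/K)e^{(s-s_1)/h}+O(h).
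\]
Thus $w$ increases to $1-\sqrt h$ in a time $\frac h2\log(1/h)+O(h)$. After the shift of time,
\[
X(0)\asymp h\log(1/h),\qquad g(0)=-a+o(1).
\]

\textit{Step 2.} We integrate along the segments from $0$ to the points of $H_a$, and we assume for the moment that $|w-1|\le2\sqrt h$. As long as $(X,g)$ is bounded, $X\notin(-\infty,0]$ and $|X|\ge X(0)/2$, we have $h/|X|=o(1)$. Hence $z=O(h)$ and
\begin{equation}\label{approx}
\dot X=Ng\,(1+o(1)),\qquad \dot g=g\,\big((N+2)X^{2/N}+o(1)\big).
\end{equation}
For $|s|\le\eta_0$, where $\eta_0$ is a small constant, it follows that
\[
X=X(0)-Nas\,(1+O(\eta_0)+o(1)).
\]
Since $\re(-s)\ge0$, this gives $|X|\ge\frac12(X(0)+Na|s|)$ and $|\arg X|\le2\pi/3$.

Every limit of $(X,g)$ as $k\to\infty$ therefore solves \eqref{lim} for $|s|\le\eta_0$, and equals $(X_a,g_a)$. By Lemma~\ref{lem:limit} and continuous dependence, the convergence extends to every bounded part of $H_a$. Once $\re s$ is sufficiently negative, $(X,g)$ is close to $(a^{N/(N+2)},0)$ and the segments are almost horizontal. From there on, \eqref{approx} shows that $|g|$ decays exponentially and that $X$ remains close to $a^{N/(N+2)}$. This verifies the conditions on $(X,g)$ and proves the last two claims in \eqref{key}. It also shows that, along every segment,
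\[
\int|X|^{2/N-1}|g|\,|ds|\le C .
\]

\textit{Step 3.} Since $h|\dot w|\le3\sqrt h$ and $h/|X|=o(1)$, differentiation of $Z$ gives $|\dot Z|\le C|X|^{2/N-1}|g|$. The total variation of $\zeta_*:=1/(1+z)$ along each segment is thus $O(h)$. By variation of constants,
\[
w(s)-\zeta_*(s)=e^{s/h}\big(w(0)-\zeta_*(0)\big)-\int_0^se^{(s-s')/h}\,\dot\zeta_*(s')\,ds' .
\]
All the exponentials have modulus at most one, and $\zeta_*=1+O(h)$. This proves the first claim in \eqref{key} and strictly improves the assumption made in Step 2. As $H_a$ is convex, continuation along segments defines a holomorphic extension.

The same formula and the decay of $g$ give the exponential convergence. Finally, on $\{g=0\}$, the function $z$ is independent of $w$, and the linearisations of $\dot X$ and $\dot g$ involve only the variation of $g$. The Jacobian is therefore triangular, with diagonal entries $1/h$, $0$ and $\kappa=(N+2)X_0^{2/N}+o(1)$.
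\end{proof}

\subsection{Passage through the stagnation point}

The equilibrium $Y_0$ corresponds to the radius $r_0=\ell X_0^{1/N}$. The reduced solution has $P<0$ on $[r_1,r_0)$. At $r_0$ we have $P=0$, $U/\theta=1+z$ and $P'=h\kappa(1+z)>0$. Define
\begin{equation}\label{gamma}
\gamma:=\frac1{h\kappa}=\frac{U(r_0)}{\theta P'(r_0)}=k\big(a^{-2/(N+2)}+o(1)\big).
\end{equation}
For fixed $k$, both $r_0$ and $\gamma$ depend continuously on the datum, because the convergence to $Y_0$ is uniform. From now on,
\[
f=\log U,\qquad j=k+1 .
\]
We call a reduced solution \textit{regular} if $|\gamma-k|\le1/2$ and it extends across $r_0$ as a solution of \eqref{red} with $U\in C^{k,1}$.

\begin{lemma}[Resonance]\label{lem:node}
Let $k$ be large and odd.
\begin{itemize}
\item[a)] If $\gamma=k\pm\frac12$, then $f^{(j)}(r)\to\pm\infty$ as $r\nearrow r_0$.
\item[b)] A regular solution is analytic at $r_0$. Its continuation to $r>r_0$ is the real orbit $s\mapsto Y(s+i\pi/\kappa)$, $s\le0$, and
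\begin{equation}\label{flip}
w(i\pi/\kappa)=1+\sqrt h\,(1+o(1)).
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
Our orbit lies in the two-dimensional unstable manifold of $Y_0$. By Lemma~\ref{lem:PD}, this manifold has real analytic coordinates $(\zeta,\omega)$ in which
\[
\dot\zeta=\kappa\zeta,\qquad \dot\omega=\gamma\kappa\omega+\beta\zeta^k,\qquad \beta=0\text{ if }\gamma\ne k .
\]
Since the fast eigenvector is $(1,0,0)$, we can normalise them so that $r-r_0=\zeta+O(\zeta^2+\omega^2)$ and $\partial_\omega Y(0,0)=(1,0,0)$. Along our orbit, $g$ decays at the rate $\kappa$ and $r<r_0$. Hence $\zeta=-\zeta_0e^{\kappa s}$ with $\zeta_0>0$, and
\[
\omega=A(-\zeta)^\gamma\quad\text{if }\gamma\ne k,\qquad \omega=(A+\beta s)\zeta^k\quad\text{if }\gamma=k,
\]
for some real $A$. Let $x=r_0-r$. If $\gamma\ne k$, the implicit function theorem expresses $\zeta/x$ as a convergent power series in $x$ and $x^{\gamma-1}$. Thus
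\begin{equation}\label{expansion}
f=(\text{analytic function of }x)-\frac A{w_0}x^\gamma+O(x^{\gamma+1}),
\end{equation}
and this expansion may be differentiated any number of times.

\textit{Part a.} Let $D(s)=\im Y(s+i\pi/\kappa)$ for real $s\le0$. On this line $\zeta$ is real, and $\omega=A\zeta_0^\gamma e^{s/h}e^{i\pi\gamma}$. Therefore
\[
e^{-s/h}D(s)\to A\zeta_0^\gamma\sin(\pi\gamma)\,(1,0,0)\qquad\text{as }s\to-\infty,
\]
and $D\equiv0$ if $A=0$. By \eqref{key}, the first component satisfies $D_1(0)=-\sqrt h\sin(\pi\gamma)+O(h)$. Since $|\sin(\pi\gamma)|=1$, we conclude that $A\ne0$.

On this line, $Y$ stays near a compact set of real points with $w=1$ and $X>0$. The vector field \eqref{sf} is real analytic there, and the derivatives of $z$ are $O(h)$. Hence
\[
|\dot D_1-D_1/h|+|\dot D_2|+|\dot D_3|\le C|D| .
\]
For small $h$, the cone $\{|D_2|+|D_3|\le|D_1|\}$ is therefore invariant as $s$ increases, and $|D_1|$ increases inside it. The function $D$ lies in this cone near $s=-\infty$, so $D_1$ has constant sign. Comparing $s=-\infty$ with $s=0$ gives $A<0$. Since $j$ is even, \eqref{expansion} yields
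\[
f^{(j)}\sim\frac{|A|}{w_0}\,\gamma(\gamma-1)\cdots(\gamma-k)\,x^{\gamma-j}\qquad\text{as }x\searrow0,
\]
which proves a).

\textit{Part b.} Since $P'(r_0)>0$, the continuation to $r>r_0$ is also an orbit in the unstable manifold, now with $\zeta>0$. It has an expansion of the same kind. If $\gamma\ne k$, boundedness of $f^{(k+1)}$ forces $\omega=0$ on both sides. If $\gamma=k$, it excludes the term $x^k\log|x|$, so that $\beta=0$, and continuity of $f^{(k)}$ forces $A$ to be the same on both sides.

In either case both orbits lie on one analytic curve $\omega=A\zeta^k$. Replacing $s$ by $s+i\pi/\kappa$ changes the sign of $\zeta$, and so maps the left orbit onto the right one. In particular $w(i\pi/\kappa)$ is real. By \eqref{key},
\[
w(i\pi/\kappa)=1-\sqrt h\,e^{i\pi\gamma}+O(h),
\]
so $\sin(\pi\gamma)=O(\sqrt h)$. As $|\gamma-k|\le1/2$ and $k$ is odd, $e^{i\pi\gamma}=-1+o(1)$. This proves \eqref{flip}.
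\end{proof}

\subsection{The front and the tail}

\begin{lemma}\label{lem:front}
Let $L=\sqrt{8N}$, and let $k$ be large and odd. Every regular solution exists on $[r_0,L]$ and satisfies there
\[
\theta h^2\le U\le2\theta,\qquad |rV'|\le Ch,\qquad P\ge C_k^{-1}(r-r_0),
\]
where $C_k$ depends only on $N$ and $k$. Moreover $U(L)<c_*$. If $c=c_*$, then $V'(L)>0$.
\end{lemma}

\begin{proof}
Let $r_2$ be the radius corresponding to $s=i\pi/\kappa$. By Lemmas~\ref{lem:limit} and \ref{lem:cont}, $r_2\asymp\ell$ and $g(r_2)\asymp1$. On $[r_0,r_2]$, the claimed bounds follow from \eqref{key}, from $rV'=2(z-c)$, and from $dg/dX\ge C^{-1}$.

Continue beyond $r_2$ as long as $r\le L$, $w\le h^{-2}$ and $|z|\le h^{3/4}$. By \eqref{flip}, $w$ increases, and $(1+z)w-1=(1+o(1))(w-1)$. Using $w$ as the independent variable, we obtain
\[
\frac{d\log g}{dw}=\frac{O(h^{3/4})}{w-1},\qquad \frac{dX}{dw}=(1+o(1))\frac{Nhgw^\theta}{w-1}.
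\]
Over this range, $\int dw/(w-1)=O(\log(1/h))$. Hence $g\asymp1$ and $X\asymp1+hw^\theta$. This gives the lower bound for $P$. Since $X\le Ch^{-N/2}$ and $1/\theta=2/N+O(h)$, it also gives
\[
w\le Ch^{-1-2/N},\qquad\text{and}\qquad U\le Ch^{1+2/N}r^{-2}\quad\text{for }r\ge C\ell .
\]
For $r_2\le r\le C\ell$ we use $U\le\theta$. Integrating \eqref{Veq} from $r_2$, we find
\begin{equation}\label{tail}
\Big|r^{N-1}e^{-r^2/4}V'(r)-c\int_{r_2}^r\rho^{N-1}e^{-\rho^2/4}d\rho\Big|\le C\big(h^{N/2}+h^{1+2/N}r^{N-2}\big).
\end{equation}
Thus $|rV'|+|z|\le Ch$. The conditions on $w$ and $z$ are both strictly improved, so the solution reaches $L$. The last two claims follow from the bound for $U$ and from \eqref{tail}, because $h^{N/2}+h^{1+2/N}=o(c_*)$ for $N\ge3$.
\end{proof}

\section{Existence of the self-similar profile}\label{sec:shoot}

We now fix an odd $k\ge3$ so large that all the preceding lemmas hold. We also require that $c_*\le1/8$, and that $|rV'|\le1/2$ for all reduced solutions up to $r_0$ and for all regular ones up to $L$. By \eqref{gamma}, we may assume
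\begin{equation}\label{ends}
\gamma>k+\tfrac12\quad\text{if }a=\tfrac12,\qquad \gamma<k-\tfrac12\quad\text{if }a=2 .
\end{equation}
For solutions of \eqref{ode} with $r_1\le r_c$, Lemma~\ref{lem:core} gives $a=-g(r_1)\asymp r_1^N/(h\ell^N)$. So we may also assume that $a\le2$ implies $r_1<r_c$. Finally, choose $\delta_0>0$ so that $|\mu-\mu_N|\le\delta_0$ implies $|\delta|\le c_*$. Constants may now depend on $k$.

\subsection{Derivative estimates near the stagnation point}

Let $\mathcal Df=f''+f'^2+(N-1)f'/r$. For $\eps\ge0$, the equation for $U$ reads
\begin{equation}\label{f0}
\eps\mathcal Df=Pf'+1+z-U/\theta .
\end{equation}
Differentiate it $i\ge1$ times, and eliminate the derivatives of $P$ by the second equation in \eqref{ode}. This gives
\begin{equation}\label{fi}
\eps(\mathcal Df)^{(i)}=Pf^{(i+1)}+q_if^{(i)}+R_i,\qquad q_i=iP'-U/\theta .
\end{equation}
Here $q_i$ is a smooth function of $(r,P,f)$, and $R_i$ is a smooth function of $(r,P,f,\dots,f^{(i-1)})$. Since $j\ge4$, the term $R_j$ is affine in $f^{(k)}$. For reduced solutions, $q_i(r_0)=(i-\gamma)P'(r_0)$ by \eqref{gamma}.

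\begin{lemma}\label{lem:der}
There is $\eta>0$ such that, with $M_0=\eta^{-7/4}$, every reduced solution with $|\gamma-k|\le1/2$ has the following properties.
\begin{itemize}
\item[a)] $r_0-\eta>r_1$ and $|f^{(j)}(r_0-\eta)|\le M_0/2$.
\item[b)] If $r\le r_0$ and $|f^{(j)}|\le M_0$ on $[r_0-\eta,r)$, then $q_j(r)M_0-|R_j(r)|\ge1$.
\item[c)] If $\gamma=k\pm\frac12$, then there is $r'\in(r_0-\eta,r_0)$ such that $|f^{(j)}|<M_0$ on $[r_0-\eta,r')$ and $\pm f^{(j)}>M_0$ on $(r',r_0)$.
\item[d)] If the solution is regular and $|f^{(j)}|\le M_0$ on $[r_0-\eta,r_0]$, then $|f^{(j)}|\le M_0/2$ on $[r_0,r_0+\eta]$.
\end{itemize}
\end{lemma}

\begin{proof}
The constants in this proof are independent of $\eta$. With $x=r_0-r$, equation \eqref{fi} gives
\[
x\,\frac{d}{dx}f^{(i)}=(\gamma-i+o(1))f^{(i)}+O(|R_i|)\qquad\text{as }x\searrow0,
\]
uniformly in the datum. We have $\gamma-i\ge1/2$ for $i<k$, and $\gamma-k\ge-1/2$. Integration towards $x=0$ and induction on $i$ yield, for small $x$,
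\begin{equation}\label{left}
|f^{(i)}|\le C\quad(i<k),\qquad |f^{(k)}|\le Cx^{-2/3},\qquad |f^{(j)}|\le Cx^{-5/3}.
\end{equation}
This proves a) for small $\eta$.

Suppose that $|f^{(j)}|\le\widetilde M$ on $[r_0-\eta,r)$. We consider two cases: either $r\le r_0$ and $\widetilde M\ge M_0$, or the solution is regular, $r\le r_0+\eta$ and $\widetilde M=M_0$. In both cases $|f^{(k)}|\le C\eta^{-2/3}+2\eta\widetilde M$. The lower derivatives are bounded, by \eqref{left} in the first case and because $\eta^2M_0\le1$ in the second. Since $j-\gamma\ge1/2$, for small $\eta$ we obtain
\begin{equation}\label{dom}
q_j\ge C^{-1},\qquad |R_j|\le C(\eta^{-2/3}+\eta\widetilde M)\le\tfrac14q_j\widetilde M .
\end{equation}
This proves b).

For c) and d) we use $Pf^{(j+1)}=-q_jf^{(j)}-R_j$. To the left of $r_0$ we have $P<0$. By \eqref{dom} with $\widetilde M=|f^{(j)}(r)|$, the function $|f^{(j)}|$ increases strictly from the first point at which it reaches $M_0$. Lemma~\ref{lem:node}a) now gives c). For a regular solution as in d), \eqref{dom} gives $|f^{(j)}(r_0)|\le M_0/4$. To the right of $r_0$ we have $P>0$, so $|f^{(j)}|$ is strictly decreasing wherever it equals $M_0/2$. This proves d).
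\end{proof}

\subsection{Exit properties}

Let $\eps>0$. Denote by $\Sigma$ the set of $(b,c)$ for which the solution of \eqref{ode} has $r_1\le r_c$ and its values at $r_1$ form an admissible datum with $|\gamma-k|\le1/2$. Here $\gamma$ and $r_0$ always refer to the reduced solution with that datum.

Fix a smooth non-decreasing function $\Theta$ with $\Theta=0$ on $(-\infty,1/2]$ and $\Theta=1$ on $[1,\infty)$. Set
\[
M(r)=M_0+M_1\,\Theta\Big(\frac{r-r_0}\eta\Big)r^{j-2},
\]
where $M_1$ is chosen below. For $r\ge r_0-\eta$ we impose the conditions
\begin{equation}\label{block}
|f^{(j)}|<M,\qquad |rV'|<1 .
\end{equation}
As long as they hold, $f$ and its first $j$ derivatives are locally bounded. The solution therefore continues to exist, with $U>0$.

\begin{lemma}\label{lem:exit}
There are $M_1,\eps_0>0$ such that the following holds for $\eps\le\eps_0$, $|\delta|\le c_*$ and $(b,c)\in\Sigma$. The solution exists with $U>0$ up to $r_0-\eta$ and satisfies \eqref{block} at that point. Let $r_e\le\infty$ be the first subsequent radius at which \eqref{block} fails.
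\begin{itemize}
\item[a)] If $r_e<\infty$, then each bound in \eqref{block} that is attained at $r_e$ is crossed transversally.
\item[b)] If $\gamma=k\pm\frac12$, then $r_e<\infty$ and $f^{(j)}(r_e)=\pm M(r_e)$.
\item[c)] Let $r_e<\infty$. Then $r_eV'(r_e)\ne1$ if $c=0$, and $r_eV'(r_e)\ne-1$ if $c=c_*$.
\item[d)] If $r_e=\infty$, then $-C\le rf'\le-1/4$ for $r\ge L$.
\end{itemize}
\end{lemma}

\begin{proof}
For $\eps=0$, equations \eqref{f0} and \eqref{fi} express each derivative of $f$ through lower ones, after division by $P$. By Lemma~\ref{lem:front}, there is thus a constant $B$ such that all regular solutions satisfy $|f^{(i)}|\le B$ on $[r_0+\eta,L]$ for $1\le i\le j$. We take $M_1$ so large that $M>B$ on this interval. Step 3 imposes one further condition on $M_1$, which is independent of $\eps$.

In Steps 1 and 2, we argue along an arbitrary sequence of parameters with $\eps\to0$ and pass to subsequences freely. By compactness, this proves the conclusions uniformly for small $\eps$. We may assume that the data at $r_1$ converge. Let $\hat f$ be the logarithm of the limiting reduced density, and let $r_0$ be its stagnation radius.

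\textit{Step 1: before the stagnation point.} By Lemma~\ref{lem:core}, $f'(r_1)$ is bounded. Equation \eqref{f0} has the form
\[
\eps(f')'=\Big(P-\eps f'-\eps\frac{N-1}r\Big)f'+1+z-\frac U\theta .
\]
While $(f,P)$ remains in a compact set with $P<0$, this equation keeps $f'$ bounded and drives it to $-(1+z-U/\theta)/P$ at a rate of order $1/\eps$. By Gr\"onwall's inequality, $(f,P)$ converges to the reduced solution uniformly up to any radius less than $r_0$.

If the derivatives of order less than $i$ are bounded, then \eqref{fi} gives $\eps f^{(i+1)}=(P+O(\eps))f^{(i)}+O(1)$. Moreover, repeated differentiation of \eqref{f0} bounds $f^{(i)}$ by a power of $1/\eps$. By induction, all derivatives are bounded on compact subsets of $(r_1,r_0)$, and $f\to\hat f$ in $C^\infty_{\rm loc}(r_1,r_0)$. Lemma~\ref{lem:der}a) shows that \eqref{block} holds initially, and Lemma~\ref{lem:der}c) gives b).

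\textit{Step 2: up to $L$.} Let $\min\{r_e,L\}\to\bar r$. By \eqref{block}, the functions $f$ are bounded in $C^j$ up to $\min\{r_e,L\}$. Their derivatives up to order $k$ therefore converge, including at the endpoint. The limit $\hat f$ solves the reduced system on $[r_0-\eta,\bar r]$ and belongs to $C^{k,1}$. If $\bar r>r_0$, it is regular. In all cases $|rV'|\le\frac12+o(1)$, so an exit with $r_e\le L$ occurs through the first bound in \eqref{block}. Suppose that $f^{(j)}(r_e)=M(r_e)$; the other sign is treated in the same way.

Assume first that $\bar r\le r_0$. Then $M=M_0$ near $r_e$. If $f^{(j+1)}(r_e)=0$, then \eqref{fi} and Lemma~\ref{lem:der}b) give
\[
\eps f^{(j+2)}(r_e)=q_jM_0+R_j+O(\eps)>0 .
\]
This contradicts $f^{(j)}<M_0$ to the left of $r_e$. Hence the crossing is transversal.

Assume next that $\bar r>r_0$. Comparing \eqref{fi}, with $i=k$, for $f$ and for $\hat f$, we obtain
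\[
\eps f^{(j+1)}(r_e)=P(r_e)\big(M(r_e)-\hat f^{(j)}(\bar r)\big)+o(1).
\]
The right side has a positive limit, by Lemma~\ref{lem:front}, Lemma~\ref{lem:der}d) and the choice of $M_1$. Thus $f^{(j+1)}(r_e)\to\infty$, and the crossing is again transversal.

If $r_e>L$, the same convergence and Lemma~\ref{lem:front} give
\begin{equation}\label{atL}
U(L)<c_*,\qquad |f^{(i)}(L)|\le B+1\quad(1\le i<j),\qquad V'(L)>0\quad\text{if }c=c_* .
\end{equation}

\textit{Step 3: beyond $L$.} On $[L,r_e]$ we have $r/4\le P\le r$ and $|z-c|\le1/2$. We claim that, for suitable constants $B_i$,
\begin{equation}\label{far}
U<c_*,\qquad |f^{(i)}|<B_ir^{i-2}\quad(1\le i<j).
\end{equation}
By \eqref{atL}, this holds at $L$ if $B_i\ge(B+2)L$. Suppose that it holds on some interval starting at $L$. Differentiating
\[
V''=\Big(\frac r2-\frac{N-1}r\Big)V'+c-U,
\]
we find $|V^{(l+1)}|\le Cr^{l-1}$ and $|z^{(l)}|\le Cr^l$ for $l\le i$, where $C$ depends only on $B_1,\dots,B_{i-1}$. Differentiating \eqref{f0} $i-1$ times then gives
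\begin{equation}\label{fari}
|\eps f^{(i+1)}-Pf^{(i)}|\le(C_i+\eps C')r^{i-1},\qquad 1\le i\le j .
\end{equation}
Here $C_i$ depends only on $B_1,\dots,B_{i-1}$, while $C'$ may depend on all the $B_l$ and on $M_1$.

Choose successively $B_i\ge4C_i+2$, then $M_1\ge4C_j+8$, and finally $\eps$ small. For $i<j$, \eqref{fari} yields $|f^{(i)}|\le(B_i-1)r^{i-2}$. Furthermore,
\[
Pf'=-(1+z-U/\theta)+O(\eps)\le-\tfrac14,
\]
so $U$ decreases. This proves \eqref{far} and d).

If $f^{(j)}=\pm M$ at $r_e$, then \eqref{fari} gives $\pm\eps f^{(j+1)}\ge r^{j-1}$ there. Since $M'=O(r^{j-3})$, the crossing is transversal. The same is true if $|rV'|=1$, because
\[
(rV')'=\Big(\frac r2-\frac{N-2}r\Big)rV'+r(c-U),\qquad \frac r2-\frac{N-2}r\ge\frac{3r}8,\qquad |c-U|\le\frac18 .
\]
This completes a). Finally, if $c=0$, then $V'<0$ on $(0,r_e]$ by \eqref{Veq}. If $c=c_*$ and $r_e>L$, then $V'>0$ on $[L,r_e]$ by \eqref{Veq}, \eqref{atL} and \eqref{far}. This proves c).
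\end{proof}

\subsection{Shooting argument}

\begin{proof}[Proof of Theorem~\ref{thm:profile}]
Fix $\mu$ and $\eps$ as in \eqref{range}. Define $\hat a(b,c)=\min\{a,2\}$ if $r_1\le r_c$, and $\hat a=2$ otherwise. This function is continuous, since $U'(r_1)<0$ and since $a\le2$ implies $r_1<r_c$. By Lemma~\ref{lem:core}b), there is a rectangle $\mathcal Q=[b_0,b_1]\times[0,c_*]$ with $\hat a<1/2$ on the side $b=b_0$ and $\hat a=2$ on the side $b=b_1$. Where $1/2\le\hat a<2$, the datum at $r_1$ is admissible by Lemma~\ref{lem:core}a). By \eqref{ends}, the subsets
\[
S_+=\{\hat a\le\tfrac12\}\cup\{\tfrac12\le\hat a<2,\ \gamma\ge k+\tfrac12\},\qquad
S_-=\{\hat a=2\}\cup\{\tfrac12\le\hat a<2,\ \gamma\le k-\tfrac12\}
\]
of $\mathcal Q$ are closed and disjoint. Together with the closed set $\Sigma\cap\mathcal Q$, they cover $\mathcal Q$.

Suppose that $r_e<\infty$ throughout $\Sigma\cap\mathcal Q$. By Lemma~\ref{lem:exit}a), $r_e$ is then continuous there. Hence the four sets
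\begin{align*}
E_1^\pm&=S_\pm\cup\{(b,c)\in\Sigma\cap\mathcal Q:\ f^{(j)}(r_e)=\pm M(r_e)\},\\
E_2^+&=\{c=c_*\}\cup\{(b,c)\in\Sigma\cap\mathcal Q:\ r_eV'(r_e)=1\},\\
E_2^-&=\{c=0\}\cup\{(b,c)\in\Sigma\cap\mathcal Q:\ r_eV'(r_e)=-1\}
\end{align*}
are closed and cover $\mathcal Q$. By Lemma~\ref{lem:exit}b) and c), $E_i^+\cap E_i^-=\emptyset$ for $i=1,2$. Choose continuous functions $G_i:\mathcal Q\to[-1,1]$ with $G_i=\pm1$ on $E_i^\pm$. By Lemma~\ref{lem:PM}, they have a common zero. That point belongs to none of the four sets, which is a contradiction.

Thus $r_e=\infty$ for some $(b,c)\in\Sigma$, and we have a global solution with $U>0$. It remains to prove the asymptotics, with constants that may now depend on $\eps$. By Lemma~\ref{lem:exit}d), $U$ decreases for $r\ge L$, and $U=O(r^{-1/4})$. Since $|rV'|<1$, we may integrate \eqref{Veq} from infinity. This gives
\[
V'=-\frac{2c}r+O\Big(\frac1{r^3}+\frac Ur\Big),\qquad z=O(r^{-2}+U).
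\]
By \eqref{f0}, the bounded function $\xi=rf'+2$ satisfies
\[
\xi'=\frac r{2\eps}\big(\xi+O(r^{-2}+U)\big).
\]
As $r^{-2}+U$ decreases, boundedness forces $|\xi|\le C(r^{-2}+U)$. Hence $\xi/r=(\log(r^2U))'$ is integrable at infinity, and all the stated asymptotics follow.
\end{proof}

\section{Blow-up in bounded domains}\label{sec:domain}

Fix $\mu$, $\eps$ and the profile. Constants may depend on these and on $\Omega$, but not on $T\in(0,1]$. Assume $x_0=0$, and write $\lambda=T-t$. By Theorem~\ref{thm:profile}, the functions in \eqref{ansatz} satisfy
\begin{equation}\label{bounds}
\bar u\asymp\frac1{|x|^2+\lambda},\qquad |\nabla\bar u|^{2/3}+|\nabla\bar v|^2+|\partial_t\bar v|\le\frac C{|x|^2+\lambda}.
\end{equation}

\subsection{The linearised problem}

Let $0<\sigma<1/4$. On $\overline\Omega\times[0,T)$ or $\R^N\times[0,T)$, we consider pairs $\Phi=(\varphi,\psi)$ with $\varphi,\psi,\nabla\psi$ continuous, and continuous sources $\mathbf f=(f_1,F,f_2)$. Their norms are
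\begin{align*}
\|\Phi\|_{\mathcal X}&=\sup\big(\lambda^{1-\sigma}|\varphi|+\lambda^{1/2-\sigma}|\nabla\psi|+T^{-\sigma}|\psi|\big),\\
\|\mathbf f\|_{\mathcal Y}&=\sup\big(\lambda^{2-\sigma}|f_1|+\lambda^{3/2-\sigma}|F|+\lambda^{1-\sigma}|f_2|\big).
\end{align*}
We say that $\Phi$ solves the \textit{free problem with source} $\mathbf f$ if
\[
\partial_t\varphi-\Delta\varphi=f_1+\nabla\cdot F,\qquad \eps\partial_t\psi-\Delta\psi-\varphi=f_2
\]
in the sense of Duhamel's formula, with the Neumann semigroup in the case of $\Omega$. Let $\mathcal G\mathbf f$ be the solution on $\Omega$ with zero initial data. By \eqref{heat}, $\|\mathcal G\mathbf f\|_{\mathcal X}\le C\|\mathbf f\|_{\mathcal Y}$. The remaining part of the linearisation at $(\bar u,\bar v)$ is
\[
\mathcal V\Phi=\big(2\mu\bar u\varphi,\ \varphi\nabla\bar v+\bar u\nabla\psi,\ 0\big),\qquad \|\mathcal V\Phi\|_{\mathcal Y}\le C\|\Phi\|_{\mathcal X}.
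\]

\begin{lemma}\label{lem:lin}
There are $\sigma\in(0,1/4)$ and $C>0$ with the following property. For each $T$ there is a linear map $\mathcal H$, defined on sources on $\R^N$ with bounded spatial support, such that $\Phi=\mathcal H\mathbf f$ solves the free problem with source $\mathbf f-\mathcal V\Phi$ and satisfies $\|\Phi\|_{\mathcal X}\le C\|\mathbf f\|_{\mathcal Y}$. Its initial value is smooth and supported in $\{|x|\le C\sqrt T\}$.
\end{lemma}

\begin{proof}
By parabolic scaling, we may assume $T=1$. Let $\mathcal Z$ be the closure of $\{(\varphi,\nabla\psi):\varphi,\psi\in C_c^\infty(\R^N)\}$ in the supremum norm. For $\Lambda>1$ and $t_i=1-\Lambda^{-2i}$, put
\[
Z_i=\big(\Lambda^{-2i}\varphi(\Lambda^{-i}\,\cdot\,,t_i),\ \Lambda^{-i}(\nabla\psi)(\Lambda^{-i}\,\cdot\,,t_i)\big).
\]
The coefficients $\bar u$ and $\nabla\bar v$ are self-similar. Hence the linear problem takes the form
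\[
Z_{i+1}=SZ_i+d_i,\qquad \|d_i\|\le C_\Lambda\Lambda^{-2\sigma i}\|\mathbf f\|_{\mathcal Y},
\]
where $S$ is a bounded operator on $\mathcal Z$ that does not depend on $i$.

Let $S_0$ be the corresponding operator without $\mathcal V$. By \eqref{heat}, $\|S_0\|\le C/\Lambda$ with $C$ independent of $\Lambda$. Fix $\Lambda$ so that $\|S_0\|<\Lambda^{-1/2}$. The difference $S-S_0$ consists of Duhamel integrals generated by $\mathcal V\Phi$. On the unit ball of $\mathcal Z$, these are uniformly H\"older continuous, and by \eqref{bounds} they tend to zero uniformly at infinity. Thus $S-S_0$ is compact. Outside the open disc of radius $\Lambda^{-1/2}$, the spectrum of $S$ therefore consists of finitely many eigenvalues of finite multiplicity.

Choose $\sigma\in(0,1/4)$ so that none of them has modulus $\Lambda^{-2\sigma}$. Let $\Pi$ be the real, finite-rank spectral projection for the eigenvalues of larger modulus, and let $S_+$ be the restriction of $S$ to its range. By density, there is a finite-dimensional space $E$ of smooth compactly supported data that $\Pi$ maps isomorphically onto this range. Choose $Z_0\in E$ with
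\[
\Pi Z_0=-\sum_{l\ge0}S_+^{-l-1}\Pi d_l .
\]
Then $\Pi Z_i=-\sum_{l\ge i}S_+^{i-l-1}\Pi d_l$. On $\ker\Pi$, the spectral radius of $S$ is less than $\Lambda^{-2\sigma}$. Summing the two geometric series gives $\|Z_i\|\le C\Lambda^{-2\sigma i}\|\mathbf f\|_{\mathcal Y}$. The bounds for $\varphi$ and $\nabla\psi$ at intermediate times follow from the rescaled problem on $[0,t_1]$. The bound for $\psi$ follows from its equation, because $\lambda^{\sigma-1}$ is integrable in time.
\end{proof}

\subsection{Localisation and fixed point argument}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\textit{Step 1: approximate solution.} Let $\overline{B_\varrho}\subset\Omega$, with $\varrho<1$ and $T\le\varrho^2$. Take $\zeta\in C_c^\infty(B_\varrho)$ with $0\le\zeta\le1$, $\zeta=1$ on $B_{\varrho/2}$ and $|\nabla\zeta|\le C/\varrho$. Put $\zeta_1(x)=\zeta(2x)$. Add a constant to $\bar v$ so that $\min_{\overline{B_\varrho}}\bar v(\cdot,0)=1$. By \eqref{bounds}, on $B_\varrho$ we have
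\begin{equation}\label{vbar}
1\le\bar v(x,0)\le C\big(1+\log(\varrho/|x|)\big),\qquad |\bar v(x,t)|\le C(1+|\log\lambda|).
\end{equation}
Set $u_a=\zeta\bar u+u_*$ and $v_a=\zeta\bar v+v_*$. Below, $C_\varrho$ may also depend on $\varrho,\alpha,u_*,v_*$.

The pair $(u_a,v_a)$ satisfies the boundary conditions. Its residuals in the two equations of \eqref{KS} have the form $f_1+\nabla\cdot F$ and $f_2$, where $F=\zeta\bar u\nabla v_*+u_*\nabla v_a$ and
\[
|f_1|+|F|\le C_\varrho\lambda^{-1},\qquad |f_2|\le C_\varrho(1+|\log\lambda|).
\]
Consequently, $(u_a,v_a)+\Phi$ is a mild solution of \eqref{KS} precisely when $\Phi$ solves the free problem on $\Omega$ with source $-\zeta_1\mathcal V\Phi+\mathcal N(\Phi)$. Here $\mathcal N$ collects the residuals, the quadratic terms $-(\mu\varphi^2,\varphi\nabla\psi,0)$, and linear terms with bounded coefficients. The linear terms have $\mathcal Y$-norm at most $C_\varrho T^{1/2}\|\Phi\|_{\mathcal X}$. Hence, on the unit ball of $\mathcal X$,
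\begin{equation}\label{N}
\|\mathcal N(0)\|_{\mathcal Y}\le C_\varrho T^{1/2-\sigma},\qquad \|\mathcal N(\Phi)-\mathcal N(\widetilde\Phi)\|_{\mathcal Y}\le C_\varrho T^\sigma\|\Phi-\widetilde\Phi\|_{\mathcal X}.
\end{equation}

\textit{Step 2: correction.} For a source $\mathbf f$ on $\Omega$, define
\[
\mathcal R\mathbf f=\mathcal G\mathbf f+\zeta\,(\varphi_1,\psi_1),\qquad (\varphi_1,\psi_1)=\mathcal H(-\zeta_1\mathcal V\mathcal G\mathbf f).
\]
Then $\|\mathcal R\mathbf f\|_{\mathcal X}\le C_\varrho\|\mathbf f\|_{\mathcal Y}$. Since $\zeta=1$ on the support of $\zeta_1$, the pair $\mathcal R\mathbf f$ solves the free problem on $\Omega$ with source
\[
\mathbf f-\zeta_1\mathcal V\mathcal R\mathbf f+\mathcal K\mathbf f .
\]
The error $\mathcal K\mathbf f$ consists of $(\zeta_1-\zeta)\mathcal V(\varphi_1,\psi_1)$ and of terms containing derivatives of $\zeta$. It is supported in $\{\varrho/4\le|x|\le\varrho\}$, where $\bar u$ and $\nabla\bar v$ are bounded. Its first two components are at most $C_\varrho(|\varphi_1|+|\nabla\psi_1|)$, and its third is at most $C_\varrho(|\psi_1|+|\nabla\psi_1|)$. Thus $\|\mathcal K\mathbf f\|_{\mathcal Y}\le C_\varrho T^{1/2}\|\mathbf f\|_{\mathcal Y}$.

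By \eqref{N} and the contraction principle, for small $T$ the equation
\[
\mathbf f=\mathcal N(\mathcal R\mathbf f)-\mathcal K\mathbf f
\]
has a solution with $\|\mathcal R\mathbf f\|_{\mathcal X}\le1$. Write $(\varphi,\psi)=\mathcal R\mathbf f$. Then $(u,v)=(u_a+\varphi,v_a+\psi)$ is a mild solution of \eqref{KS} on $[0,T)$.

\textit{Step 3: initial data and blow-up.} The functions $\varphi(\cdot,0)$ and $\psi(\cdot,0)$ are smooth and supported in $\{|x|\le C\sqrt T\}$. They satisfy
\[
|\varphi(\cdot,0)|\le T^{\sigma-1},\qquad |\nabla\psi(\cdot,0)|\le T^{\sigma-1/2},\qquad |\psi(\cdot,0)|\le T^\sigma .
\]
For small $T$, on this support we have $\zeta=1$, $\bar u(\cdot,0)\ge(CT)^{-1}$ and $\bar v(\cdot,0)\ge1$. Hence $u_0,v_0\ge0$. By \eqref{bounds} and \eqref{vbar},
\[
\|u_0-u_*\|_{L^p(\Omega)}+\|v_0-v_*\|_{W^{1,q}(\Omega)}\le C\big(\varrho^{N/p-2}+\varrho^{N/q-1}\big)+o(1)\qquad\text{as }T\to0 .
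\]
We make this smaller than $\iota$ by choosing first $\varrho$ and then $T<\iota$.

By \eqref{heat} and Gr\"onwall's inequality, mild solutions with $u$ and $\nabla v$ locally bounded in time are unique. Thus $(u,v)$ is the classical solution on $[0,T)$. Finally, $\lambda(u-\bar u)=\lambda(\zeta-1)\bar u+\lambda u_*+\lambda\varphi=O(\lambda^\sigma)$, which is \eqref{asymp}. Since $U(0)>0$, it follows that $T_{\max}=T$.
\end{proof}

\section{Further comments}\label{sec:comments}

\begin{itemize}
\item \textit{Scope.} The blow-up data depend on $\eps$. Corollary~\ref{cor} therefore does not contradict convergence for a fixed smooth datum. It shows that a boundedness criterion for all solutions of the limit system can fail for the original system, however small $\eps$ is. We give no explicit values for $\delta_0$ and $\eps_0$, and we make no claim for $\mu<\mu_N-\delta_0$ or about the stability of the profile.

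\item \textit{The limiting threshold.} In convex domains, Corollary~\ref{cor} and \cite{Jia} give $\mu_N+\delta_0\le\mu^*(\eps)\le N/4$ for small $\eps>0$. It remains open whether $\mu^*(\eps)$ has a limit as $\eps\searrow0$, and what its value is.

\item \textit{Several species.} Consider a Lotka--Volterra system in the general class at the end of \cite{RTY} in which one species is attracted by its own parabolic signal. Setting the other species and signals to zero gives \eqref{KS} after rescaling, so the same obstruction occurs for $N\ge3$. The two-prey, one-predator model of \cite{RTY} has no self-attraction and is not covered.

\item \textit{Related techniques.} Liu, Wang and Zhou \cite{LWZ} neglect the diffusion of the population and select profiles by smoothness, in the parabolic-elliptic case with $\mu<1/3$. Smooth passage through a node at nearly integer eigenvalue ratios appears in the implosion profiles of Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS}. Its selection by small diffusion is a nonlinear form of Ackerberg--O'Malley resonance \cite{AO}. Continuation along neutral paths in complex time comes from the theory of delayed loss of stability \cite{Nei}, and the exit argument is of Wa\.zewski type. Localising a self-similar solution up to finitely many unstable modes is also an established idea; see Collot and Zhang \cite{CZ} for the parabolic-elliptic Keller--Segel system.
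\end{itemize}

\appendix
\section{Standard tools}

The first statement combines the analytic unstable manifold theorem with the Poincar\'e--Dulac theorem; for the latter, see \cite[Chapter 5]{Arn}.

\begin{lemma}\label{lem:PD}
Suppose that a real analytic vector field in $\R^3$ has an equilibrium with eigenvalues $0$, $\kappa$ and $\gamma\kappa$, where $\kappa>0$ and $\gamma>1$. Near the equilibrium, the orbits that converge to it exponentially as $s\to-\infty$ form a two-dimensional real analytic manifold. In suitable real analytic coordinates on this manifold, the system reads $\dot\zeta=\kappa\zeta$, $\dot\omega=\gamma\kappa\omega+\beta\zeta^\gamma$, where $\beta=0$ unless $\gamma$ is an integer.
\end{lemma}

\begin{lemma}[Poincar\'e--Miranda]\label{lem:PM}
Let $G_1,G_2$ be continuous on a closed rectangle. Suppose that $G_1$ is positive on one vertical side and negative on the other, and that $G_2$ is positive on one horizontal side and negative on the other. Then $G_1$ and $G_2$ have a common zero.
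\end{lemma}

Finally, let $G(t,x,y)$ be the heat kernel of $\R^N$ or the Neumann heat kernel of $\Omega$. We define $e^{t\Delta}\nabla\cdot F=-\int\nabla_yG(t,\cdot,y)\cdot F(y)\,dy$. This agrees with the usual meaning for smooth $F$ with $F\cdot\nu=0$ on $\Gamma$. The maximum principle and the Gaussian bounds for the gradient of $G$ give, on bounded time intervals,
\begin{equation}\label{heat}
\|e^{t\Delta}\varphi\|_\infty\le\|\varphi\|_\infty,\qquad \|\nabla e^{t\Delta}\varphi\|_\infty\le Ct^{-1/2}\|\varphi\|_\infty,\qquad \|e^{t\Delta}\nabla\cdot F\|_\infty\le Ct^{-1/2}\|F\|_\infty .
\end{equation}

\end{document}
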